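\documentclass[12pt,letterpaper]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1in]{geometry}

\title[Strong cosmic censorship with $T^2$ symmetry]{Strong cosmic censorship for vacuum spacetimes with $T^2$ symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{note}[thm]{Remark}

\newcommand{\D}{\mathcal{D}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\lie}{\mathfrak{t}}
\newcommand{\reals}{\mathbb{R}}
\newcommand{\pd}{\partial}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\begin{abstract}
We prove strong cosmic censorship for vacuum spacetimes whose Cauchy surface is compact, orientable and invariant under a two-dimensional torus: for an open and dense set of smooth data, the maximal globally hyperbolic development has no $C^{1,1}$ extension. This includes the unpolarized Gowdy spacetimes on $S^3$, $S^2\times S^1$ and lens spaces. On $T^3$ we show that every non-flat development with nonzero twist is inextendible.
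\end{abstract}

\maketitle

\section{Introduction}

Initial data for the vacuum Einstein equations consist of a Riemannian metric $h$ and a symmetric tensor $k$ on a three-manifold $\Sigma$, subject to
\begin{equation}\label{eq:constraints}
\operatorname{Scal}_h+(\tr k)^2-|k|^2=0,\qquad \dive k-d\tr k=0 .
\end{equation}
They determine a maximal globally hyperbolic development $(M,g)$ \cite{CBG}. We study whether this spacetime can be continued. By an \emph{extension} we mean a smooth isometric embedding of $M$ as a proper open subset of a connected Lorentzian four-manifold whose metric is locally $C^{1,1}$. Every $C^2$ extension is of this kind, and the larger manifold need not satisfy any field equation or have any symmetry. The strong cosmic censorship conjecture predicts that for generic data there is no extension.

A classical test case is that of compact $\Sigma$ with two commuting Killing fields, introduced by Gowdy \cite{Gowdy}. Its global Cauchy problem was solved by Moncrief \cite{Moncrief}, Chru\'sciel \cite{Chrusciel}, Berger, Chru\'sciel, Isenberg and Moncrief \cite{BCIM}, and Isenberg and Weaver \cite{IW}. Such a spacetime is called a Gowdy spacetime if its twist constants vanish, and is called polarized if the Killing fields can be chosen orthogonal.

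Chru\'sciel, Isenberg and Moncrief \cite{CIM} proved the conjecture for polarized Gowdy spacetimes. Ringstr\"om \cite{RingVel,RingSCC} proved it for all Gowdy spacetimes on $T^3$, by determining the generic asymptotics at the singularity. To our knowledge the other two cases have remained open; see the surveys \cite{Isenberg,RingLR}.

The first is that of unpolarized Gowdy spacetimes on $S^3$, $S^2\times S^1$ and lens spaces, where the action has axes. St\aa hl \cite{Stahl} studied these by Fuchsian methods, and Hennig and Ansorg \cite{HA} and Beyer and Hennig \cite{BH} studied large families with Cauchy horizons.

The second is that of nonzero twist on $T^3$. Here numerical work indicates an oscillatory singularity \cite{BIW}, and asymptotics are known only in special regimes, such as polarized perturbations of certain Kasner solutions \cite{ABIO}. Dafermos and Rendall proved inextendibility in the expanding direction \cite{DR1}. They also proved strong cosmic censorship in the presence of collisionless matter \cite{DR2}, and Smulevici \cite{Smulevici} added a cosmological constant. In the contracting direction these arguments need the matter to reach a contradiction.

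We settle both cases. Our assumptions are as follows:
\begin{enumerate}
\item[(A1)] $\Sigma$ is closed, connected and orientable, with a fixed effective smooth action of the torus $T^2$,
\item[(A2)] $(h,k)$ is a smooth invariant solution of \eqref{eq:constraints}, and
\item[(A3)] the development of $(h,k)$ is not flat.
\end{enumerate}
Under (A1), $\Sigma$ is $T^3$, $S^3$, $S^2\times S^1$ or a lens space \cite{Chrusciel}. Assumption (A3) is an open condition which only discards spacetimes locally isometric to Minkowski space. Let $\D$ be the set of data satisfying these assumptions, with the $C^\infty$ topology.

\begin{thm}\label{thm:main}
There is an open and dense subset of $\D$ for which the maximal globally hyperbolic development has no extension.
\end{thm}

This follows from two more precise statements. The twist is defined in Section~\ref{sec:killing}.

\begin{thm}\label{thm:twist}
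If $\Sigma=T^3$ and $(h,k)\in\D$ has nonzero twist, then its maximal globally hyperbolic development has no extension.
\end{thm}

\begin{thm}\label{thm:axis}
Suppose $\Sigma\neq T^3$. There are an open dense set $\D_0\subset\D$ and a continuous map $(h,k)\mapsto\Delta$ from $\D_0$ to $C^\infty([0,\pi];[-1,1])$ with the following properties.
\begin{enumerate}
\item If the maximal globally hyperbolic development has an extension, then $\Delta=-1$ on a nonempty open interval.
\item For an open and dense set of data, $\Delta>-1$ on $(0,\pi)$.
\end{enumerate}
\end{thm}

The construction of $\Delta$ starts from the idea of Baskin \cite{Baskin}, who built on work of Vasy \cite{Vasy}. He resolved the fundamental solution on an asymptotically de Sitter space by blowing up the places where the light cone meets infinity, and obtained the asymptotics of solutions by integrating on the resolved space. The singularity of a Gowdy spacetime is conformal infinity for a two-dimensional de Sitter metric on the orbit space, and we resolve the light cone of one of its points in the same spirit. The model kernel is explicit here, so we need the resolution but not the parametrix.

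For the nonlinear equations, integration against the kernel becomes parallel transport for a flat connection. This connection is a real form of the Lax pair of Belinskii and Zakharov \cite{BZ} and Maison \cite{Maison}, which was applied to Gowdy horizons in \cite{HA,BH}. We compute the transport in two ways: at the front face of the blow-up, where a horizon forces $\Delta=-1$, and on a Cauchy surface, where $\Delta$ can be perturbed. Our analysis of extensions begins with an idea of Dafermos and Rendall \cite{DR1,DR2}: the Killing fields extend to the boundary, and their span contains its null direction.

The proofs do not require a description of the generic singularity. In particular, we make no claim about curvature blow-up in the twisted case or along the axes.

There are three parts to the paper. Sections~\ref{sec:killing} through \ref{sec:model} set up the geometry. After an outline in Section~\ref{sec:outline}, Sections~\ref{sec:transport} and \ref{sec:front} construct $\Delta$. Sections~\ref{sec:boundary} through \ref{sec:scc} prove the theorems.

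\section{Spacetimes with two Killing fields}\label{sec:killing}

We recall some standard facts from \cite{Chrusciel,BCIM}. The torus acts on $M$ by isometries with spacelike orbits. We identify its Lie algebra $\lie$ with a space of commuting Killing fields, fix a basis $X,Y$, and define $R\geq0$, $P$ and $Q$ by
\[
R^2=g(X,X)g(Y,Y)-g(X,Y)^2,\qquad e^P=\frac{g(Y,Y)}{R},\qquad Q=\frac{g(X,Y)}{g(Y,Y)} .
\]
If $\Sigma=T^3$, the action is free. Otherwise $\Sigma/T^2$ is an interval. Each endpoint then corresponds to an \emph{axis}, on which a one-dimensional subspace of $\lie$ vanishes, and $P,Q$ are defined off the axes.

For $Z\in\lie$, write
\begin{equation}\label{eq:twist}
X^\flat\wedge Y^\flat\wedge dZ^\flat=c(Z)\,d\mathrm{vol}_g .
\end{equation}
In vacuum $c(Z)$ is constant. We call the linear functional $c$ the \emph{twist}. It vanishes if there is an axis.

When $c=0$, the metric off the axes has the form
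\begin{equation}\label{eq:metric}
g=-R^{-1/2}e^{a}\,du\,dv+R\left(e^P(dy+Q\,dx)^2+e^{-P}dx^2\right),
\end{equation}
with $X=\pd_x$, $Y=\pd_y$ and null coordinates $u=t-\theta$, $v=t+\theta$. Set
\[
\beta=dP+ie^PdQ=\beta_u\,du+\beta_v\,dv,\qquad \omega=e^PdQ,\qquad D=d+i\omega .
\]
These are the pullbacks of a coframe and connection form of the hyperbolic plane, and $d\omega=\re\beta\wedge\im\beta$. The vacuum equations imply $R_{uv}=0$ and
\begin{gather}
2R\,D_u\beta_v=2R\,D_v\beta_u=-R_u\beta_v-R_v\beta_u,\label{eq:wavemap}\\
a_uR_u=R_{uu}+\tfrac12R|\beta_u|^2,\qquad a_vR_v=R_{vv}+\tfrac12R|\beta_v|^2 .\label{eq:ray}
\end{gather}
On a slice of constant $t$, the constraints \eqref{eq:constraints} are equivalent to \eqref{eq:ray}, read with $R_{uu}=-\pd_\theta R_u$ and $R_{vv}=\pd_\theta R_v$.

A change of basis of $\lie$ with determinant one preserves $R$ and acts on $(P,Q)$ by a hyperbolic isometry. For some real function $\varphi$, its effect is
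\begin{equation}\label{eq:gauge}
\beta\mapsto e^{i\varphi}\beta,\qquad\omega\mapsto\omega-d\varphi .
\end{equation}

\section{The Cauchy problem}\label{sec:cauchy}

We use two global existence theorems.

\begin{thm}[\cite{Moncrief,Chrusciel} for $c=0$; \cite{BCIM,IW} for $c\ne0$]\label{thm:areal}
If $\Sigma=T^3$ and $(h,k)\in\D$, then the maximal globally hyperbolic development is $(0,\infty)\times T^3$, with $R$ as first coordinate. The gradient of $R$ is timelike and its level sets are Cauchy surfaces.
\end{thm}

\begin{defn}
If $\Sigma\neq T^3$, we let $\D_0\subset\D$ consist of the data for which the restrictions of $R_u$ and $R_v$ to the initial surface have only simple zeros.
\end{defn}

This is the genericity condition of \cite{Chrusciel}. We check in Lemma~\ref{lem:dense} that $\D_0$ is open and dense.

\begin{thm}[\cite{Chrusciel}]\label{thm:square}
Data in $\D_0$ have a smooth globally hyperbolic vacuum development $(0,\pi)_t\times\Sigma$ of the form \eqref{eq:metric}, with $0\leq\theta\leq\pi$ and $R=R_0\sin t\sin\theta$ for a constant $R_0>0$. The function $R^{-1/2}e^a$ and the inner products of the Killing fields are smooth on $(0,\pi)\times[0,\pi]$.
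\end{thm}

Regularity at the axes rests on the theorem of Christodoulou and Tahvildar-Zadeh \cite{CTZ}. For data in $\D_0$, we let $M$ denote this development from now on. Any extension of the maximal development is also an extension of $M$. We rescale $X$ and $Y$ so that $R_0=1$, and put
\begin{equation}\label{eq:UV}
U=-\cos u,\qquad V=-\cos v,\qquad R=\tfrac12(V-U),\qquad S=\tfrac12(V+U).
\end{equation}
The diagonals $u=0$ and $v=\pi$ divide the square $0<t,\theta<\pi$ into four open triangles, on each of which $(R,S)$ are coordinates. The gradient of $R$ is timelike exactly in the two triangles adjacent to $t=0$ and $t=\pi$. On $u=0$ we have $R_u=0$ and $R_{uu}=-\frac12$, so \eqref{eq:ray} gives
\begin{equation}\label{eq:matching}
R|\beta_u|^2=1\quad\text{on }u=0 .
\end{equation}

We also use Cauchy stability \cite[Chapter 15]{RingBook}: if vacuum data converge in $C^\infty$, their developments, suitably identified, converge in $C^\infty$ on each compact slab of the limiting development. The identifications are equivariant if one uses the wave map gauge relative to the invariant limiting metric. Thus, to prove that a property of maximal developments is dense, we may perturb the data on any invariant Cauchy surface.

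It also follows that $(P,Q)\in C^\infty((0,\pi)^2)$ depends continuously on the data in $\D_0$, because the coordinates can be recovered from the metric. Indeed, $R_0$ is the value of $R$ at its unique critical point, which is nondegenerate. The function $S$ vanishes there and satisfies $dS=\pm{*dR}$ on the orbit space, with a fixed sign. This determines $U$ and $V$. Finally, $\sin(u/2)$ is a smooth square root of $(1+U)/2$, which vanishes to exactly second order on a null curve, and $v$ is found in the same way. Each step is continuous in $C^\infty$ on compact sets.

The only estimate we need near the singularities says that the orbit space has finite area.

\begin{lem}\label{lem:area}
For data in $\D_0$, we have $\int_MR^{-1}\,d\mathrm{vol}_g<\infty$.
\end{lem}

\begin{proof}
The integral is a constant multiple of $\iint R^{-1/2}e^a\,dt\,d\theta$. Since $R^{-1/2}$ is integrable on the square, it suffices to bound $e^a$. By Theorem~\ref{thm:square}, $e^a$ is bounded for $\pi/8\leq t\leq7\pi/8$.

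From a point with $t\leq\pi/8$ and $\theta\leq\pi/2$, follow the line of constant $u$ up to $t=\pi/8$. At its endpoint $\pi/8\leq v\leq3\pi/4$, so $e^{-a}R_v=\frac12e^{-a}\sin v$ is bounded below there by a positive constant. By \eqref{eq:ray},
\[
\pd_v(e^{-a}R_v)=-\tfrac12e^{-a}R|\beta_v|^2\leq0 .
\]
The same lower bound therefore holds at the starting point, and this bounds $e^a$. The reflections $\theta\mapsto\pi-\theta$ and $t\mapsto\pi-t$ cover the remaining points.
\end{proof}

\section{The de Sitter model and a blow-up}\label{sec:model}

We first explain the polarized case, which motivates the definitions. If $Q=0$, then \eqref{eq:wavemap} reads $P_{RR}+R^{-1}P_R-P_{SS}=0$, or
\[
\left((R\pd_R)^2-R\pd_R-R^2\pd_S^2+\tfrac14\right)(R^{1/2}P)=0 .
\]
This is the Klein--Gordon equation of \cite{Baskin} for the de Sitter metric $R^{-2}(-dR^2+dS^2)$, with $n=2$ and $\lambda=-\frac14$. Its indicial roots coincide, so $P$ behaves like $b(S)\log R$. As the pole of the fundamental solution tends to the boundary point $S=w$, its leading coefficient is a multiple of
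\begin{equation}\label{eq:kernel}
\left(R^2-(S-w)^2\right)_+^{-1/2},
\end{equation}
and pairing Cauchy data with this kernel gives $b(w)$. The kernel is singular at its vertex and along its light cone. We now resolve both singularities.

Return to general data in $\D_0$. Fix $\sigma\in(0,\pi)$, let $w=-\cos\sigma$, and define the rectangle
\[
\Pi_\sigma=\{U<w<V\}=\{|u|<\sigma,\ \sigma<v<2\pi-\sigma\}.
\]
Its sides form the light cone from $(t,\theta)=(0,\sigma)$, reflected at the axes. It has one vertex on each side of the square. On $\Pi_\sigma$ put
\[
p=\sqrt{w-U},\qquad q=\sqrt{V-w}.
\]
Then \eqref{eq:kernel} equals $1/(pq)$, and
\begin{equation}\label{eq:pq}
2R=p^2+q^2,\qquad R_u=pp_u,\qquad R_v=qq_v .
\end{equation}
Define
\begin{equation}\label{eq:eta}
\eta=\frac pq\,\beta_v\,dv-\frac qp\,\beta_u\,du .
\end{equation}

Along the open sides of $\Pi_\sigma$ we use $p$ or $q$ as boundary defining function. Near $u=\pm\sigma$, the coordinate $u$ is a smooth function of $p^2$, so $du/p$ is a smooth form. The same holds for $dv/q$ on the other two sides. Hence $\eta$ and $\omega$ are smooth up to the open sides.

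We blow up each vertex by using coordinates $r\geq0$ and $|\chi|\leq\pi/2$, where
\[
R=r,\qquad S=w+r\sin\chi .
\]
The front face is $r=0$. For small $r>0$, the arc $\Gamma_r$ of constant $r$ joins the two sides that meet at the vertex. On it $p^2=r(1-\sin\chi)$, $q^2=r(1+\sin\chi)$ and $dU=dV=pq\,d\chi$. Writing $\beta=\beta_R\,dR+\beta_S\,dS$, we find
\begin{equation}\label{eq:onarc}
\eta=r(\beta_R-\sin\chi\,\beta_S)\,d\chi,\qquad\omega=re^PQ_S\cos\chi\,d\chi\qquad\text{on }\Gamma_r .
\end{equation}
In the polarized case $\eta$ is closed, and its integral over $\Gamma_r$ at the vertex on $t=0$ is $\pi b(w)$.

\section{Outline of the argument}\label{sec:outline}

In general $\eta$ is not closed. We show that it is instead the differential, in a moving frame, of a map from $\Pi_\sigma$ to the unit sphere. This map is constant on each side of $\Pi_\sigma$, and $\Delta(\sigma)$ is the inner product of its values on the two sides that meet at $t=0$.

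Next we suppose that an extension exists. Its boundary contains a Lipschitz hypersurface on which $R=0$, and this forces the twist to vanish. If there are axes, Lemma~\ref{lem:area} shows that part of the hypersurface is a nondegenerate Killing horizon. Such a horizon determines the limits of $\eta$ and $\omega$ at the front face, and gives $\Delta=-1$.

Finally, $\Delta(\sigma)=-1$ means that two points of the sphere are antipodal. This condition has codimension two, so generic data avoid it for every $\sigma\in(0,\pi)$.

\section{The transport equation}\label{sec:transport}

We seek an orthonormal frame $(\Psi,e_1,e_2)$ of $\reals^3$, depending on a point of $\Pi_\sigma$, such that with $e=e_1+ie_2$,
\begin{equation}\label{eq:transport}
d\Psi=\re(\bar\eta\,e),\qquad de=-\eta\,\Psi-i\omega\,e .
\end{equation}
This is a linear system with skew-symmetric coefficients. Its integrability conditions are
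\[
D_u\eta_v=D_v\eta_u,\qquad d\omega=-\re\eta\wedge\im\eta .
\]
The two factors in \eqref{eq:eta} have product $-1$, so $\re\eta\wedge\im\eta=-\re\beta\wedge\im\beta$. This gives the second condition. For the first, \eqref{eq:pq} and \eqref{eq:wavemap} give
\begin{align*}
D_u\eta_v-D_v\eta_u&=\frac{p_u}{q}\beta_v+\frac{q_v}{p}\beta_u+\frac{p^2+q^2}{pq}D_u\beta_v\\
&=\frac{R_u\beta_v+R_v\beta_u+2RD_u\beta_v}{pq}=0 .
\end{align*}

The frame therefore exists on the simply connected set $\Pi_\sigma$. It extends to the open sides because the coefficients are smooth there. By \eqref{eq:eta}, $\Psi_v=0$ where $p=0$ and $\Psi_u=0$ where $q=0$. Under \eqref{eq:gauge}, the pair $(\Psi,e^{i\varphi}e)$ solves the new system. We record the result.

\begin{prop}\label{prop:frame}
The system \eqref{eq:transport} has an orthonormal solution on $\Pi_\sigma$, unique up to a constant orthogonal transformation. The map $\Psi$ is unaffected by changes of basis of $\lie$ with determinant one. It takes constant values $n_1,n_2,n_3,n_4\in S^2$ on the open sides
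\[
v=\sigma,\qquad u=-\sigma,\qquad v=2\pi-\sigma,\qquad u=\sigma,
\]
respectively.
\end{prop}

\begin{defn}
We set $\Delta(\sigma)=n_1\cdot n_2$.
\end{defn}

\section{The front face}\label{sec:front}

We now compute the transport near a vertex. Norms of differentials are taken in the coordinates $(R,S)$.

\begin{lem}\label{lem:front}
Fix a vertex of $\Pi_\sigma$ and a sequence $r_j\to0$. Suppose that, uniformly on $\Gamma_{r_j}$,
\[
RP_R\to b,\qquad RP_S\to0,\qquad Re^P|dQ|\to0
\]
for a constant $b$. Then the values of $\Psi$ on the two adjacent sides have inner product $\cos\pi b$. In particular, they are antipodal if, uniformly on $\Gamma_{r_j}$,
\begin{equation}\label{eq:horizonlike}
R\,|d\log g(Y,Y)|\to0,\qquad g(Y,Y)\,|dQ|\to0 .
\end{equation}
\end{lem}

\begin{proof}
By \eqref{eq:onarc}, $\eta\to b\,d\chi$ and $\omega\to0$ uniformly. For the limiting system, $\Psi$ moves along a great circle with speed $|b|$ for time $\pi$. The inner product of the endpoints does not depend on $j$, so it equals $\cos\pi b$. Since $P=\log g(Y,Y)-\log R$, condition \eqref{eq:horizonlike} gives the hypotheses with $b=-1$.
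\end{proof}

The lemma applies at the two vertices on the axes. Choose the basis so that $X$ vanishes on the axis in question. Near the vertex, $(R,S)$ are smooth coordinates up to the axis and $g(Y,Y)$ is smooth and positive. On the axis $g(X,Y)=0$, and for every vector $E$,
\[
E\,g(X,Y)=g(\nabla_EX,Y)=-g(\nabla_YX,E)=-g(\nabla_XY,E)=0 .
\]
Thus $dQ=0$ on the axis and \eqref{eq:horizonlike} holds. We obtain $n_4=-n_1$ and $n_3=-n_2$, and so
\begin{equation}\label{eq:threeways}
\Delta=n_1\cdot n_2=n_3\cdot n_4=-n_4\cdot n_2 .
\end{equation}
In particular, the vertices on $t=0$ and $t=\pi$ give the same function.

\begin{prop}\label{prop:smooth}
The function $\Delta$ extends smoothly to $[0,\pi]$, with $\Delta(0)=\Delta(\pi)=-1$. The resulting map $\D_0\to C^\infty([0,\pi])$ is continuous.
\end{prop}

\begin{proof}
We integrate \eqref{eq:transport} along a slice $t=t_1$, on which
\begin{equation}\label{eq:onslice}
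\eta=\left(p^2\beta_v+q^2\beta_u\right)\frac{d\theta}{pq}.
\end{equation}
If $t_1<\min(\sigma,\pi-\sigma)$, the slice crosses $\Pi_\sigma$ along the segment
\begin{equation}\label{eq:seg1}
\theta=\sigma+t_1\sin\chi,\qquad|\chi|\leq\pi/2,
\end{equation}
and $\Psi$ runs from $n_1$ to $n_2$. As a function of $\theta$, $p^2q^2$ has simple zeros at the two ends. Hence $d\theta/(pq)$ is a smooth multiple of $d\chi$, and the coefficients of \eqref{eq:transport} are smooth in $(\chi,\sigma)$.

For small $\sigma$ take $t_1=\pi/4$. The crossing is now
\begin{equation}\label{eq:seg2}
\theta=t_1+\sigma\sin\chi,\qquad|\chi|\leq\pi/2,
\end{equation}
and $\Psi$ runs from $n_4$ to $n_2$. Here $q$ is smooth and positive, and
\[
p^2=\cos(\sigma\sin\chi)-\cos\sigma=\tfrac12\sigma^2\cos^2\chi\,\left(1+O(\sigma^2)\right),
\]
where the last factor is smooth. The coefficients are therefore smooth down to $\sigma=0$. At $\sigma=0$, $\omega$ vanishes and $\eta$ becomes
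\begin{equation}\label{eq:eta0}
\eta_0=2\sqrt R\,\beta_u\,d\chi,
\end{equation}
with the coefficient evaluated at $t=\theta=t_1$. By \eqref{eq:matching} this coefficient has modulus $2$. So $\Psi$ goes once around a great circle, and \eqref{eq:threeways} gives $\Delta(0)=-1$. The reflection $\theta\mapsto\pi-\theta$ handles $\sigma=\pi$.

Locally in $\sigma\in[0,\pi]$, these computations use $(P,Q)$ only on a compact subset of the open square. Continuity in the data follows from Section~\ref{sec:cauchy}.
\end{proof}

\section{The boundary of an extension}\label{sec:boundary}

Let $M$ be one of the spacetimes of Theorems~\ref{thm:areal} and \ref{thm:square}, and suppose that it has an extension $\widetilde M$. We use the following general fact.

\begin{prop}[{\cite[Section 2]{Sbierski}}]
Let a time-oriented globally hyperbolic spacetime $M$ have an extension $\widetilde M$ with continuous metric. After possibly reversing time, there are a coordinate box $(x^0,x')$ in $\widetilde M$ and a Lipschitz function $f$ with graph in the box such that
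\[
W=\{x^0<f(x')\}\subset M,\qquad H=\{x^0=f(x')\}\subset\widetilde M\setminus M,
\]
and $H$ is achronal in the box.
\end{prop}

We shrink the box slightly, so that the metric is $C^{1,1}$ on $\overline W$ and the bottom face is a compact subset of $M$. Call $z\in H$ \emph{regular} if $f$ is differentiable there. Almost every point is regular. At such a point $T_zH$ contains no timelike vector, by achronality.

\begin{lem}\label{lem:extend}
Each $Z\in\lie$ extends to a $C^{1,1}$ vector field on $\overline W$, tangent to $H$ at regular points. Moreover $R=0$ on $H$.
\end{lem}

\begin{proof}
The second covariant derivative of a Killing field is a contraction of the field with the curvature. Thus the components of $(Z,\nabla Z)$ satisfy a linear first order system on $W$ with bounded coefficients. Integrating upward from the bottom face shows that they are bounded. Their derivatives are then bounded, so they are Lipschitz on the Lipschitz domain $W$. The Christoffel symbols are also Lipschitz, and so $Z\in C^{1,1}(\overline W)$.

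Extend $Z$ to a Lipschitz field on the box. If it were transverse to $H$ at a regular point $z$, its integral curve through $z$ would lie in $W$ for small times of one sign. That part of the curve lies in a torus orbit, which is a compact subset of $M$. This would give $z\in M$, which is false.

A sequence in $W$ converging to a point of $H$ leaves every compact subset of $M$. The sets $\{\epsilon\leq R\leq\epsilon^{-1}\}$ are compact and $R$ is bounded on $W$, so $R\to0$ along the sequence.
\end{proof}

\begin{lem}\label{lem:null}
Let $z\in H$ be regular, with $X\wedge Y\neq0$ at $z$. There is $\xi\in\lie$, unique up to scale, such that $\xi(z)$ is null and $T_zH=\xi(z)^\perp$. For $Z\in\lie$,
\begin{equation}\label{eq:criterion}
c(Z)=0\quad\Longleftrightarrow\quad d\big(g(\xi,Z)\big)\text{ vanishes on }T_zH .
\end{equation}
Furthermore $c(\xi)=0$.
\end{lem}

\begin{proof}
Since $R(z)=0$, the plane spanned by $X$ and $Y$ is degenerate, and contains a nonzero null vector $\xi(z)$. The hyperplane $T_zH$ contains $\xi(z)$ and no timelike vector, so it is $\xi(z)^\perp$.

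Change basis so that $X=\xi$. Then $Y$ is spacelike at $z$. Choose $E\perp Y$ so that $\xi,Y,E$ span $T_zH$, and let $N$ be transverse to $T_zH$. Then
\[
(\xi^\flat\wedge Y^\flat\wedge dZ^\flat)(N,Y,\xi,E)=g(\xi,N)\,g(Y,Y)\,dZ^\flat(\xi,E).
\]
The first two factors are nonzero. Since $\mathcal L_\xi Z^\flat=0$, Cartan's formula shows that the last is $-E\,g(\xi,Z)$. The invariant function $g(\xi,Z)$ is annihilated by $\xi$ and $Y$, and \eqref{eq:twist} holds on $\overline W$ by continuity. This proves \eqref{eq:criterion}.

At $z$ we have $g(\xi,\xi)=g(\xi,Y)=0$, so $d(R^2)=g(Y,Y)\,d(g(\xi,\xi))$. The left side vanishes on $T_zH$ because $R^2=0$ on $H$. Hence $c(\xi)=0$.
\end{proof}

It is classical that the twist vanishes in the presence of a Killing horizon generated by a fixed element of $\lie$. The last statement of the lemma prevents $\xi$ from varying along $H$ when $c\neq0$.

\begin{proof}[Proof of Theorem~\ref{thm:twist}]
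Suppose that $c\neq0$ and that an extension exists. By \eqref{eq:twist}, $X\wedge Y\neq0$ on $\overline W$. Choose the basis with $c(X)=0$ and $c(Y)\neq0$. By Lemma~\ref{lem:null}, we may take $\xi=X$ at every regular point. Thus $g(X,Y)$ vanishes at all regular points, and by continuity on all of $H$. Now \eqref{eq:criterion} gives $c(Y)=0$, a contradiction.
\end{proof}

\section{The horizon}\label{sec:horizon}

We keep the notation of the last section and turn to data in $\D_0$, for which $c=0$.

\begin{prop}\label{prop:horizon}
If $M$ has an extension, then $\Delta=-1$ on a nonempty open interval.
\end{prop}

\begin{proof}
The function $\rho=R^2$ belongs to $C^{1,1}(\overline W)$ and vanishes on $H$. If $d\rho$ vanished on all of $H$, we would have $R\leq C(f-x^0)$ on $W$. Then $\int_WR^{-1}d\mathrm{vol}_g=\infty$, contradicting Lemma~\ref{lem:area}. So $d\rho\neq0$ at some $z\in H$, and we may take $z$ to be regular. We work in a small neighborhood of $z$ in $\overline W$.

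Since $\ker d\rho=T_zH$ at $z$, we have $\pd_0\rho\neq0$, and $\rho$ is comparable to $f-x^0$. Every Lipschitz function vanishing on $H$ is therefore $O(\rho)$. Also $X\wedge Y\neq0$ at $z$, because $\rho$ is quadratic in $X\wedge Y$. After a change of basis with determinant one, the field $\xi$ of Lemma~\ref{lem:null} at $z$ is $X$. Then $g(Y,Y)$ is bounded below and $Q$ is $C^{1,1}$.

At a nearby regular point $z'$ we have $\xi=X-Q(z')Y$, so
\[
g(\xi,Y)=g(Y,Y)\big(Q-Q(z')\big).
\]
By \eqref{eq:criterion}, $dQ$ vanishes on $T_{z'}H$. The Lipschitz function $Q|_H$ is thus constant, and equal to $Q(z)=0$. Hence $T_{z'}H=X^\perp$ at all regular points, and $\nabla\rho$ is parallel to $X$ on $H$. With the nonvanishing Lipschitz function $\kappa=\pd_0\rho/g(X,\pd_0)$, we obtain
\begin{equation}\label{eq:gradrho}
\nabla\rho=\kappa X+O(\rho),\qquad Q=O(\rho),\qquad g(X,X)=\frac{\rho}{g(Y,Y)}+O(\rho^2).
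\end{equation}

Since $X\rho=0$, the squared length of $\nabla\rho-\kappa X$ is $g(\nabla\rho,\nabla\rho)+\kappa^2g(X,X)$. This is $O(\rho^2)$, and so
\[
L:=-g(\nabla R,\nabla R)=\frac{\kappa^2}{4g(Y,Y)}+O(\rho).
\]
Thus $L$ lies between two positive constants. Our neighborhood projects into one of the two triangles where $\nabla R$ is timelike, and there the metric of the orbit space is $L^{-1}(-dR^2+dS^2)$. If $\phi$ is an invariant function that is $C^1$ up to $H$, then $X\phi=0$ and \eqref{eq:gradrho} give
\begin{equation}\label{eq:dR}
\pd_R\phi=-\frac{g(\nabla\rho,\nabla\phi)}{2RL}=O(R).
\end{equation}

The forms $d\rho$ and $Y^\flat$ are Lipschitz and independent, and their common kernel at $z$ contains a spacelike vector. We can therefore choose a Lipschitz vector field $E$ with
\[
E\rho=0,\qquad g(E,Y)=0,\qquad g(E,E)=1 .
\]
By \eqref{eq:gradrho}, $g(E,X)=O(\rho)$. The orbits have the orthogonal frame $Y$, $X-QY$, and the second vector has squared length $\rho/g(Y,Y)$. The component of $E$ along the orbit thus has squared length $O(\rho)$. It follows that $E$ projects to $(ES)\pd_S$, with $(ES)^2=L(1+O(\rho))$. So
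\begin{equation}\label{eq:dS}
|\pd_S\phi|\leq C|E\phi| .
\end{equation}
The function $EQ$ vanishes at regular points, and hence on $H$, so it is $O(\rho)$. Applying \eqref{eq:dR} and \eqref{eq:dS} to $\log g(Y,Y)$ and to $Q$, we see that both quantities in \eqref{eq:horizonlike} are $O(R)$.

Finally, take $z_j\in W$ with $z_j\to z$, and let $r_j=R(z_j)$. The integral curve of $E$ through $z_j$ stays in $\{R=r_j\}$, so it does not meet $H$. It remains in our neighborhood for a time independent of $j$. Its projection is an arc $\{R=r_j,\ S\in I_j\}$, where $I_j\subset(-1,1)$ has length bounded below. Along a subsequence, all the $I_j$ contain a fixed open interval $I$.

If $-\cos\sigma\in I$, then for large $j$ these arcs contain the arcs $\Gamma_{r_j}$ at the vertex of $\Pi_\sigma$ on $t=0$, or at the one on $t=\pi$. Lemma~\ref{lem:front} and \eqref{eq:threeways} give $\Delta(\sigma)=-1$.
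\end{proof}

\section{Perturbations of the data}\label{sec:perturb}

In this section $\Sigma\neq T^3$. All perturbations are supported away from the axes, so they preserve smoothness on $\Sigma$.

Let $\zeta\in C_c^\infty((0,\pi);\mathbb C)$. On a slice of constant $t$, \emph{adding $\zeta$} means keeping $P$ and $Q$ fixed and changing $P_t$ and $Q_t$ so that both $\beta_u$ and $\beta_v$ increase by $\zeta$. If $R$ and $R_t$ are also kept fixed, then \eqref{eq:ray} determines the new $a_u$ and $a_v$ wherever $R_uR_v\neq0$. Integrating $a_\theta=a_v-a_u$ from the left, we find that near $\theta=\pi$ the function $a$ changes by the constant
\[
\I(\zeta)=\int_0^\pi\frac R2\left(\frac{|\beta_v+\zeta|^2-|\beta_v|^2}{R_v}-\frac{|\beta_u+\zeta|^2-|\beta_u|^2}{R_u}\right)d\theta .
\]
If the two quotients are smooth and $\I(\zeta)=0$, we obtain new vacuum data. The linearization at zero is
\[
\I'(0)\zeta=\re\int_0^\pi\bar\gamma\,\zeta\,d\theta,\qquad\gamma=R\left(\frac{\beta_v}{R_v}-\frac{\beta_u}{R_u}\right).
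\]

\begin{lem}\label{lem:dense}
The set $\D_0$ is open and dense in $\D$.
\end{lem}

\begin{proof}
Choose null coordinates in which the initial surface has constant $t$. Near the axes the normal derivative of $R$ is $O(R)$, while its unit tangential derivative stays away from zero, uniformly for nearby data. So the zeros of $R_uR_v$ stay in a compact subinterval of $(0,\pi)$, and openness follows. The same observation shows that $R_u$ and $R_v$ both change sign.

Let $\theta_*$ be the largest zero of $R_uR_v$. Since $R_u$ depends only on $u$ and $R_v$ only on $v$, a small deformation of the slice arranges that just one of them vanishes at $\theta_*$. On $(\theta_*,\pi)$, equation \eqref{eq:ray} gives
\[
\pd_\theta\log\frac{e^a}{|R_uR_v|}=\frac R2\left(\frac{|\beta_v|^2}{R_v}-\frac{|\beta_u|^2}{R_u}\right).
\]
If $\gamma$ vanished on this interval, the common value of $\beta_u/R_u$ and $\beta_v/R_v$ would be bounded near $\theta_*$, and so would the right side. This is impossible, because the logarithm tends to infinity. Hence $\gamma(\theta_1)\neq0$ for some $\theta_1\in(\theta_*,\pi)$.

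Let $J\subset(0,\theta_1)$ be a compact interval whose interior contains all zeros of $R_uR_v$. The curves $\beta_u(J)$ and $\beta_v(J)$ have measure zero in $\mathbb C$. We can therefore add an arbitrarily small $\zeta$, constant on $J$ and supported in $(0,\theta_1)$, after which $\beta_u$ and $\beta_v$ have no zeros in $J$.

To restore the constraints, first keep $a$ and $a_t$ fixed. Solve \eqref{eq:ray} and $R_\theta=R_v-R_u$ from the left, as a linear system of ordinary differential equations for $(R,R_u,R_v)$. Between $J$ and $\theta_1$, interpolate $R$ and $R_t$ back to their old values, now solving \eqref{eq:ray} for $a_u$ and $a_v$. The only change remaining near $\theta=\pi$ is a small constant added to $a$. Since $\gamma(\theta_1)\neq0$, we can remove it by adding a further small function supported near $\theta_1$.

For the resulting data, all zeros of $R_u$ and $R_v$ lie in $J$. They are simple by \eqref{eq:ray}.
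\end{proof}

Now take data in $\D_0$, use the coordinates of Theorem~\ref{thm:square}, and consider a slice $t=t_1<\pi/2$. The simple zeros of $R_u$ and $R_v$ are at $\theta=t_1$ and $\theta=\pi-t_1$. The quotients in $\I(\zeta)$ are smooth whenever $\zeta$ vanishes at these two points.

By \eqref{eq:matching}, $\gamma$ has a pole at $t_1$. So every punctured neighborhood of $t_1$ supports a function $\zeta_*$ with $\I'(0)\zeta_*\neq0$. Let $\zeta_s$ depend linearly on $s\in\reals^m$ and vanish at $t_1$ and $\pi-t_1$. The implicit function theorem gives a smooth function $\ell$ with $\ell(0)=0$ and
\begin{equation}\label{eq:correct}
\I\big(\zeta_s+\ell(s)\zeta_*\big)=0
\end{equation}
for small $s$. This produces a smooth family of vacuum data. They have the same $R$ and $R_t$, hence the same $U$ and $V$ with critical values $-1$ and $1$. The slice is therefore still $t=t_1$, with the same $\theta$, in the coordinates of each perturbed development. Along it $\omega$ is unchanged, and by \eqref{eq:onslice} adding $\zeta$ changes $\eta$ by
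\begin{equation}\label{eq:deltaeta}
\frac{2R}{pq}\,\zeta\,d\theta .
\end{equation}

\begin{prop}\label{prop:interior}
For each compact interval $K\subset(0,\pi)$, the data with $\Delta>-1$ on $K$ are open and dense in $\D_0$.
\end{prop}

\begin{proof}
Openness follows from Proposition~\ref{prop:smooth}. For density, choose $t_1$ with $K\subset(3t_1,\pi-3t_1)$. For $\sigma$ near $K$, the segments \eqref{eq:seg1} lie in $(2t_1,\pi-2t_1)$. We take $\zeta_s$ supported in this interval and $\zeta_*$ supported outside it, so that the correction in \eqref{eq:correct} does not affect these segments.

Normalize the frame to be the standard basis of $\reals^3$ at the left end of the segment, so that $n_1$ is fixed. By variation of constants and \eqref{eq:deltaeta}, the derivative of $n_2$ in the direction $\zeta$ is
\[
\int_{\sigma-t_1}^{\sigma+t_1}\frac{2R}{pq}\left((n_2\cdot\Psi)\,\hat\zeta-(n_2\cdot\hat\zeta)\,\Psi\right)d\theta,\qquad\hat\zeta=\re(\bar\zeta e).
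\]
Near the right end, $\Psi$ is close to $n_2$ and $(e_1,e_2)$ is close to an orthonormal basis of $T_{n_2}S^2$. Taking real and imaginary $\zeta$ concentrated there, we see that this derivative maps onto $T_{n_2}S^2$.

By compactness, there is a family $\zeta_s$, $s\in\reals^m$, for which $(\sigma,s)\mapsto n_2$ is a submersion near $K\times\{0\}$. The set where $n_2=-n_1$ is then a manifold of dimension $m-1$, and its projection to $\reals^m$ has measure zero. For almost every small $s$, we thus have $\Delta>-1$ on $K$.
\end{proof}

\begin{prop}\label{prop:ends}
The data for which $1+\Delta$ vanishes to finite order at both $0$ and $\pi$ are open and dense in $\D_0$.
\end{prop}

\begin{proof}
The condition at each endpoint is open, so by reflection it suffices to prove density at $\sigma=0$. Take $t_1=\pi/4$ and use the segment \eqref{eq:seg2}, with the frame normalized at its left end. By \eqref{eq:threeways},
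\[
1+\Delta=\tfrac12|n_2-n_4|^2,
\]
and $n_4$ is fixed.

Let $\zeta_s$ be supported near $t_1$, and equal to $s(\theta-t_1)^2\beta_u$ in a smaller neighborhood of $t_1$. For small $\sigma$ the segment misses the support of $\zeta_*$. By \eqref{eq:deltaeta} and \eqref{eq:eta0}, the change in $\eta$ is
\[
s\sigma^2\sin^2\chi\;\eta_0+O(\sigma^3).
\]
The unperturbed coefficients are $\eta_0+O(\sigma)$ and $O(\sigma)$. At $\sigma=0$ they describe a great circle traversed with speed $2$, and $\int_{-\pi/2}^{\pi/2}2\sin^2\chi\,d\chi=\pi$. Variation of constants therefore gives
\[
n_2(\sigma,s)=n_2(\sigma,0)+\pi s\sigma^2\,\mathbf t+O(\sigma^3),
\]
where $\mathbf t$ is the unit tangent of that circle at its endpoint. Hence $\pd_\sigma^2n_2(0,s)\neq0$ for all but at most one $s$. For these $s$, the function $1+\Delta$ vanishes to order at most four.
\end{proof}

\section{Strong cosmic censorship}\label{sec:scc}

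\begin{proof}[Proof of Theorem~\ref{thm:axis}]
Lemma~\ref{lem:dense} and Propositions~\ref{prop:smooth} and \ref{prop:horizon} give everything except part (2).

Let $\mathcal O\subset\D_0$ be nonempty and open. By Proposition~\ref{prop:ends}, the sum of the orders of vanishing of $1+\Delta$ at $0$ and $\pi$ has a finite minimum on $\mathcal O$. Both orders are upper semicontinuous, so both are constant near a minimizer. By Taylor's theorem and Proposition~\ref{prop:smooth}, there are $\epsilon>0$ and a nonempty open set $\mathcal O'\subset\mathcal O$ on which
\[
\Delta>-1\quad\text{on }(0,\epsilon]\cup[\pi-\epsilon,\pi).
\]
Proposition~\ref{prop:interior} with $K=[\epsilon,\pi-\epsilon]$ now gives a nonempty open subset of $\mathcal O'$ on which $\Delta>-1$ throughout $(0,\pi)$. Since $\mathcal O$ was arbitrary, this proves (2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
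If $\Sigma\neq T^3$, apply Theorem~\ref{thm:axis}. If $\Sigma=T^3$, the condition $c\neq0$ is open, and by Theorem~\ref{thm:twist} we only need to show that it is dense.

Suppose $c=0$. By Theorem~\ref{thm:areal} and Cauchy stability, we may work on a Cauchy surface of constant $R$. Let $\nu$ be the unit normal to the orbits in this surface. It is geodesic, and $\dive\nu=\nu\log R=0$. The trace $\tau$ of $k$ along the orbits is nowhere zero, because $\nabla R$ is timelike. Evaluating \eqref{eq:twist} on an adapted frame gives $c(Z)=\pm2R\,k(\nu,Z)$, so $k(\nu,Z)=0$ for $Z\in\lie$.

Define an invariant one-form by $\alpha(X)=1$ and $\alpha(Y)=\alpha(\nu)=0$. Put
\[
\mu=\nu^\flat\otimes\alpha+\alpha\otimes\nu^\flat,\qquad k_s=k+s\mu+s^2\frac{|\alpha|^2}{\tau}\,\nu^\flat\otimes\nu^\flat .
\]
The two added terms change $(\tr k)^2-|k|^2$ by $-2s^2|\alpha|^2$ and $2s^2|\alpha|^2$, so the first constraint is preserved.

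For the second, note that $\dive(\phi\,\nu^\flat\otimes\nu^\flat)=d\phi$ for every invariant function $\phi$. The tensor $\mu$ is trace free, and
\[
(\dive\mu)(Z)=\dive\big(\alpha(Z)\nu\big)=0\quad(Z\in\lie),\qquad(\dive\mu)(\nu)=\dive\alpha^\sharp-\langle\mu,\nabla\nu\rangle=0 .
\]
In the last equality we used that $\alpha^\sharp$ is invariant and tangent to the orbits, and that $\nabla\nu$ has only tangential components. Thus $(h,k_s)$ solves \eqref{eq:constraints} and tends to $(h,k)$ as $s\to0$. Its twist satisfies $c(X)=\pm2Rs$, which is nonzero for $s\neq0$.
\end{proof}

\begin{note}
The function $\Delta$ has a simple meaning, which was not needed above. Ringstr\"om \cite{RingVel} showed that the limits in Lemma~\ref{lem:front} exist at every point of a $T^3$ Gowdy singularity, with $|b|$ equal to the asymptotic velocity. By finite speed of propagation, the same holds at the vertices of $\Pi_\sigma$ on $t=0$ and $t=\pi$. If $v_-$ and $v_+$ denote the asymptotic velocities at the two singularities, then
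\[
\cos\pi v_-(\sigma)=\Delta(\sigma)=\cos\pi v_+(\pi-\sigma).
\]
These functions are therefore smooth for all data in $\D_0$, although the velocities themselves may be discontinuous.
\end{note}

\end{document}
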